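\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amscd,amsthm}

\theoremstyle{plain}
\newtheorem{sbthm}[subsubsection]{Theorem}
\newtheorem{sbprop}[subsubsection]{Proposition}
\newtheorem{sbcor}[subsubsection]{Corollary}
\newtheorem{sblem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{para}[subsection]{}
\newtheorem{sbpara}[subsubsection]{}

\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\MR}{\mathrm{MR}}
\newcommand{\MM}{\mathrm{MM}}
\newcommand{\gm}{\mathrm{gm}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tcof}{tcof}
\DeclareMathOperator*{\hocolim}{hocolim}

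\begin{document}

\title{On smooth models of mixed motives}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Jannsen's category of mixed motives is generated by the cohomology of smooth varieties. We prove that it contains the realizations of all geometric motives, so that it coincides with Huber's category. This is deduced from a geometric theorem: after finitely many suspensions by ${\mathbb P}^1$ and by $\Gm$, every finite motivic space has the homotopy type of a smooth affine hypersurface of degree at most three. We give consequences for Nori motives, for periods, and for motivic spheres.
\end{abstract}

\noindent{\bf Contents}

\smallskip
\S\ref{intro}. Introduction

\S\ref{prep}. Preparations on motivic spaces

\S\ref{models}. Smooth models

\S\ref{motives}. Mixed motives

\S\ref{examples}. Examples

\section{Introduction}\label{intro}

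\begin{para}
Let $k$ be a field which can be embedded in $\C$. This paper compares two Tannakian subcategories of the category of mixed realizations over $k$:

\medskip

(1) the category $\MM_{\sm}(k)$ generated by the cohomology of smooth quasi-projective varieties, and

(2) the category $\MM_{\gm}(k)$ generated by the cohomology of all geometric motives in the sense of Voevodsky.

\medskip

The first is Jannsen's category of mixed motives (\cite{Ja}, \S4). The second is Huber's (\cite{Hu1}, \cite{Hu2}; see also \cite{HMS}, \S6.3). It contains the first. It also contains the cohomology of singular varieties and of pairs, and the realizations which Deligne attached to unipotent fundamental groups (\cite{De2}, \cite{DG}). The question left by these definitions is whether the second category is strictly larger. We know of no earlier answer. We prove that the two categories are equal.
\end{para}

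\begin{para}
Section \ref{prep} collects what we need from motivic homotopy theory. Section \ref{models} contains the geometric construction. It works over any noetherian ring of finite Krull dimension and does not use resolution of singularities. The comparison of (1) and (2) is in Section \ref{motives}, and Section \ref{examples} gives explicit equations in some cases.

The closest earlier work concerns smooth models of motivic homotopy types. Asok, Doran and Fasel \cite{ADF} showed that split smooth affine quadrics are motivic spheres, and asked which other spheres have smooth models. Asok, Dubouloz and {\O}stv{\ae}r \cite{ADO} showed that the ${\mathbb P}^1$-suspension of a pointed smooth affine scheme is again represented by a smooth affine scheme, namely by a deformation to the normal cone. We use their idea in \ref{ss:def}. Their theorem starts from a space which already has a smooth model, whereas ours starts from an arbitrary finite homotopy colimit of smooth schemes.
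\end{para}

\begin{para}
Here is the result of Section \ref{models}. Put $T=S^1\wedge\Gm\simeq{\mathbb P}^1$. A motivic space is called finite if it is built from smooth affine schemes by finitely many homotopy pushouts.

\medskip

\noindent{\bf Theorem (cf.\ Theorem \ref{main}).}
Let $\cX$ be a finite pointed motivic space. For every sufficiently large $b$, and every $a$ which is sufficiently large in terms of $b$, the space $T^{\wedge a}\wedge\Gm^{\wedge b}\wedge\cX$ is equivalent to a smooth hypersurface of degree $\le3$ in an affine space.

\medskip

The proof has three steps. We first write $S^1\wedge\cX$ as the total cofiber of an $r$-dimensional cube of smooth affine schemes. By $r$ deformations to the normal cone, the cube becomes a single smooth family $U\to\A^r$. The part of $U$ over the hyperplane $t_1+\dots+t_r=1$ is a smooth divisor, and the quotient of $U$ by this divisor is a suspension of $\cX$. Finally we replace this pair by one hypersurface.

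The choice of the hyperplane imitates Hattori's theorem that a general affine hyperplane in $(\C^\times)^r$ has the homotopy type of the $(r-1)$-skeleton of the torus (\cite{Hat}). The last step combines Jouanolou's device (\cite{Jou}) with a variant of the affine modifications of Kaliman and Zaidenberg (\cite{KaZ}).
\end{para}

\begin{para}
Here is the result of Section \ref{motives}.

\medskip

\noindent{\bf Theorem (= Theorem \ref{jannsen}).}
(1) For every geometric motive $M$ over $k$ and every $i$, the mixed realization $H^i(M)$ is a direct summand of $H^n(W)(m)$ for some smooth affine hypersurface $W$ of degree $\le3$ and some integers $n,m$.

(2) We have $\MM_{\sm}(k)=\MM_{\gm}(k)$. Every object of this category is a subquotient of a single $H^n(W)(m)$ with $W$ as in (1).

\medskip

The last assertion also holds for Nori motives (Corollary \ref{nori}). Moreover, up to a power of $2\pi i$, every period is an integral over a cycle without boundary on a smooth affine variety (Corollary \ref{periods}). The Tate twist in the theorem cannot be omitted (\ref{kummer}).
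\end{para}

\section{Preparations on motivic spaces}\label{prep}

In Sections \ref{prep} and \ref{models}, $S$ is an affine noetherian scheme of finite Krull dimension. Smooth morphisms are of finite type. Affine spaces, $\Gm$ and products are taken over $S$ unless another base is indicated.

\subsection{Motivic spaces}

\begin{sbpara}
For a noetherian scheme $B$ of finite dimension, let $\cH(B)$ be the $\infty$-category of motivic spaces over $B$ (\cite{MV}). Colimits, cofibers and cocartesian squares are meant in the homotopical sense. For a morphism $Y\to X$, we write $X/Y$ for the pointed space $\cof(Y_+\to X_+)$. We point $\Gm$ by $1$. The symbol $\Gm^r$ denotes the cartesian power, and $\Gm^{\wedge r}$ denotes the smash power.
\end{sbpara}

\begin{sbpara}\label{facts}
We use Zariski descent and the following facts (\cite{MV}, \S3; see also \cite{Hoy}, \S\S3--4).

(1) A torsor under a vector bundle on a smooth $B$-scheme $X$ is equivalent to $X$. We have $\A^c/(\A^c\smallsetminus0)\simeq T^{\wedge c}$.

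(2) For $f\colon B'\to B$, the base change of smooth schemes extends to a functor $f^*\colon\cH(B)\to\cH(B')$ which preserves colimits. If $f$ is smooth, the functor which regards a smooth $B'$-scheme as a $B$-scheme extends to a functor $f_\sharp\colon\cH(B')\to\cH(B)$ which preserves colimits.

(3) Let $i$ be a closed immersion into $B$ and $j$ the complementary open immersion. A morphism $\varphi$ of $\cH(B)$ is an equivalence if $i^*\varphi$ and $j^*\varphi$ are equivalences. This follows from the gluing theorem, \cite{MV}, \S3, Theorem 2.21.

(4) For a closed immersion $Z\subset X$ of smooth $B$-schemes, $X/(X\smallsetminus Z)$ is equivalent to the Thom space of the normal bundle (\cite{MV}, \S3, Theorem 2.23). This equivalence is natural for morphisms $(X',Z')\to(X,Z)$ of such pairs for which $Z'=X'\times_XZ$ and the normal bundle of $Z'$ maps isomorphically to the pullback of that of $Z$.
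\end{sbpara}

\subsection{Finite spaces and cubes}

The two lemmas of this subsection are formal.

\begin{sbpara}
The {\it finite} spaces form the smallest full subcategory of $\cH(S)$ which contains the smooth affine $S$-schemes and is stable under equivalences and pushouts. By Zariski descent, all smooth $S$-schemes are finite. A pointed space is called finite if its underlying space is finite. Finite pointed spaces are stable under cofibers and smash products.

Let $\mathcal A$ be the category of smooth affine $S$-schemes. A {\it finite cell complex} is a simplicial presheaf on $\mathcal A$ obtained from the empty presheaf by finitely many ordinary pushouts along maps $X\times\partial\Delta^q\to X\times\Delta^q$ with $X\in\mathcal A$. It has {\it dimension $\le n$} if only integers $q\le n$ are used. The dimensions of the schemes $X$ play no role in this notion.
\end{sbpara}

\begin{sblem}\label{cell}
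Every finite space is represented by a finite cell complex.
\end{sblem}

\begin{proof}
By \cite{AHW}, \S\S2.3, 3.2 and 3.3, $\cH(S)$ is presented by the left Bousfield localization of the projective model structure on simplicial presheaves on $\mathcal A$ at the following maps:

\smallskip

(a) the projections $X\times\A^1\to X$;

(b) for each Nisnevich square in $\mathcal A$ with base $X$, the map to $X$ from the double mapping cylinder of its three other corners;

(c) the map from the empty presheaf to the presheaf represented by the empty scheme.

\smallskip

Replace each of these by the inclusion of its source in its mapping cylinder. Let $J$ consist of the pushout products of these inclusions with the maps $\partial\Delta^q\to\Delta^q$, together with the horn inclusions $X\times\Lambda^q_i\to X\times\Delta^q$. Each member of $J$ is a motivic equivalence obtained by attaching finitely many cells to a finite cell complex. A simplicial presheaf is fibrant if and only if it has the extension property for $J$ (cf.\ \cite{DRO}, \S2).

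Let $K$ be a finite cell complex. The small object argument gives a fibrant replacement $K^f$ by attaching members of $J$ to $K$. Finite cell complexes are finitely presentable, and the members of $J$ are monomorphisms. Hence a map from a finite cell complex to $K^f$ factors through a subobject $K'$ obtained from $K$ by finitely many of these attachments. This $K'$ is a finite cell complex equivalent to $K$.

Now let $K_1\leftarrow K_0\to K_2$ be a diagram in $\cH(S)$ whose objects are finite cell complexes. After enlarging $K_1$ and $K_2$ in this way, both arrows are maps of simplicial presheaves. The pushout is represented by their double mapping cylinder, which is a finite cell complex.
\end{proof}

\begin{sbpara}
An {\it $r$-cube} is a contravariant functor $I\mapsto X_I$ on the ordered set of subsets of a set with $r$ elements. The {\it total cofiber} of a cube $F$ of pointed spaces is
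$$\tcof(F)=\cof\Big(\hocolim_{I\ne\emptyset}F_I\to F_\emptyset\Big).$$
For $r=0$ this is $F_\emptyset$. For $r\ge1$, we may regard $F$ as a morphism $F'\to F''$ of $(r-1)$-cubes, and $\tcof(F)$ is the total cofiber of the $(r-1)$-cube $\cof(F'\to F'')$.
\end{sbpara}

\begin{sblem}\label{cube}
Let $\cX$ be a pointed space whose underlying space is represented by a finite cell complex of dimension $\le n$. Then there is an $(n+1)$-cube $X$ of smooth affine $S$-schemes such that $S^1\wedge\cX\simeq\tcof(X_+)$.
\end{sblem}

\begin{proof}
Let $K$ be such a complex. For a nonempty subset $I$ of $\{0,\dots,n\}$, let $K(I)$ be the presheaf of simplices of $K$ of degree $|I|-1$. Inclusions of subsets induce face maps. We claim that the natural map
$$\hocolim_{I\ne\emptyset}K(I)\longrightarrow K$$
is an equivalence on sections over each object of $\mathcal A$. By \cite{Lu}, Lemma 1.2.4.17, the left side is the homotopy colimit of $K$ over $\Delta_{\le n}^{\mathrm{op}}$. For a simplicial set, this homotopy colimit is the $n$-skeleton. All the simplicial sets of sections of $K$ are $n$-skeletal, which proves the claim.

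Each $K(I)$ is a finite coproduct of representable presheaves. Let $X_I$ be the disjoint union of the representing schemes. By the Yoneda lemma, a face map sends each summand into one summand by a morphism of schemes. Thus the $X_I$ form a diagram of schemes, and $K(I)\to X_I$ is a natural equivalence in $\cH(S)$. Complete the cube by $X_\emptyset=S$. Then $\tcof(X_+)$ is the cofiber of $\cX_+\to S^0$. This is the unreduced suspension of $\cX$, which is $S^1\wedge\cX$ because $\cX$ is pointed.
\end{proof}

\subsection{Deformation to the normal cone}\label{ss:def}

\begin{sbpara}\label{defspace}
Let $B$ be an affine scheme smooth over $S$. Let $Y\subset X$ be a closed immersion of smooth affine $B$-schemes, with ideal $\mathfrak a\subset\cO(X)$. Put
$$D(X,Y)=\Spec\cO(X)[t,\,t^{-1}\mathfrak a].$$
This affine scheme is smooth over $B\times\A^1$, where $t$ is the coordinate of $\A^1$. Its part over $t\ne0$ is $X\times\Gm$, and its part over $t=0$ is the normal bundle of $Y$ in $X$ (cf.\ \cite{Fu}, Chapter 5).

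A $B$-morphism $X\to X'$ which sends $Y$ into $Y'$ pulls the ideal of $Y'$ back into $\mathfrak a$. It therefore induces a morphism $D(X,Y)\to D(X',Y')$ over $B\times\A^1$. We stress that no transversality is needed for this functoriality. In particular there is a natural morphism $Y\times\A^1=D(Y,Y)\to D(X,Y)$.
\end{sbpara}

The next lemma and its corollary are essentially in \cite{ADO}. We need the lemma over the base $B\times\A^1$.

\begin{sblem}\label{push}
The square
$$\begin{CD}
Y\times\Gm @>>> X\times\Gm\\
@VVV @VVV\\
Y\times\A^1 @>>> D(X,Y)
\end{CD}$$
is cocartesian in $\cH(B\times\A^1)$.
\end{sblem}

\begin{proof}
By \ref{facts} (2) and (3), we may check this over $t\ne0$ and over $t=0$ separately. Over $t\ne0$, both vertical arrows are isomorphisms. Over $t=0$, the schemes in the upper row are empty, and the lower arrow is the zero section of a vector bundle.
\end{proof}

\begin{sbcor}\label{susp}
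Let $V=\{F=0\}\subset\A^N$ be a hypersurface which is smooth of relative dimension $N-1$ over $S$ and has an $S$-point. Then $W=\{uw=F\}\subset\A^{N+2}$ is smooth over $S$, has an $S$-point, and satisfies $W\simeq T\wedge V$.
\end{sbcor}

\begin{proof}
We have $W=D(\A^N,V)$ with $t=u$. By Lemma \ref{push} and \ref{facts} (1), (2), $W$ is the pushout in $\cH(S)$ of $V\leftarrow V\times\Gm\to\Gm$. This is the join of two pointed spaces, hence it is $S^1\wedge\Gm\wedge V$. Its base point is the image of the base point of $V\times\Gm$.
\end{proof}

\section{Smooth models}\label{models}

\subsection{From cubes to pairs}

\begin{sbpara}\label{bracket}
Fix $r\ge1$, and let $L\subset\A^r$ be the hyperplane $t_1+\dots+t_r=1$. For a scheme $Z$ smooth over $\A^r$, put
$$Z_L=Z\times_{\A^r}L,\qquad\langle Z\rangle=Z/Z_L.$$
Both $Z$ and $Z_L$ are smooth over $S$, and we regard $\langle Z\rangle$ as a pointed space over $S$. The functor $\langle\ \rangle$ has the following properties.

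(1) It sends morphisms which are equivalences in $\cH(\A^r)$ to equivalences, and squares which are cocartesian in $\cH(\A^r)$ to cocartesian squares. This follows from \ref{facts} (2).

(2) For $X$ smooth over $S$, we have $\langle X\times Z\rangle\simeq X_+\wedge\langle Z\rangle$, naturally in $X$.

(3) Suppose that $Z$ is the pullback of a smooth $\A^{r-1}$-scheme $Z'$ by the projection which forgets one coordinate $t_j$. Then $\langle Z\rangle$ is contractible. Indeed, the equation of $L$ can be solved for $t_j$, so $Z_L$ is a section of $Z=Z'\times\A^1\to Z'$.
\end{sbpara}

\begin{sblem}\label{torus}
We have $S^r\wedge\langle\Gm^r\rangle\simeq T^{\wedge r}$. Hence, for $c\ge r$,
$$T^{\wedge c}\wedge\langle\Gm^r\rangle\simeq T^{\wedge c}\wedge\Gm^{\wedge r}.$$
\end{sblem}

\begin{proof}
For $I\subset\{1,\dots,r\}$, let $A_I\subset\A^r$ be the open set where $t_i$ is invertible for all $i\in I$. We compute the total cofiber of $I\mapsto\langle A_I\rangle$ in two ways.

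By \ref{bracket} (3), all vertices except $\langle\Gm^r\rangle$ are contractible. So the total cofiber is $S^r\wedge\langle\Gm^r\rangle$.

On the other hand, the open sets $A_{\{i\}}$ cover $\A^r\smallsetminus0$, which contains $L$. By Zariski descent, the total cofiber of $I\mapsto(A_I)_+$ is $\A^r/(\A^r\smallsetminus0)\simeq T^{\wedge r}$, and that of $I\mapsto(A_I\cap L)_+$ is contractible. This proves the first assertion. The second follows from $T^{\wedge c}=S^c\wedge\Gm^{\wedge c}$.
\end{proof}

\begin{sbprop}\label{pair}
Let $X$ be an $r$-cube of smooth affine $S$-schemes. Then there is an affine scheme $U$, smooth over $\A^r$, such that
$$U/U_L\simeq\langle\Gm^r\rangle\wedge\tcof(X_+).$$
\end{sbprop}

\begin{proof}
Let $0\le j\le r$. If $Z$ is an $(r-j)$-cube of smooth affine $\A^j$-schemes, then $Z\times\Gm^{r-j}$ is a cube of smooth $\A^r$-schemes. Put
$$\tau_j(Z)=\tcof\,\langle Z\times\Gm^{r-j}\rangle.$$
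By \ref{bracket} (2), $\tau_0(X)\simeq\langle\Gm^r\rangle\wedge\tcof(X_+)$. A $0$-cube over $\A^r$ is a single scheme $U$, and $\tau_r(U)=U/U_L$. So it suffices to prove the following.

\medskip

{\bf Claim.} Let $1\le j\le r$, and let $Z$ be an $(r-j+1)$-cube of smooth affine schemes over $B=\A^{j-1}$. Then there is an $(r-j)$-cube $D$ of smooth affine schemes over $\A^j$ with $\tau_j(D)\simeq\tau_{j-1}(Z)$.

\medskip

Regard $Z$ as a morphism $P\to Q$ of $(r-j)$-cubes. We first arrange that every $P_I\to Q_I$ is a closed immersion. For each vertex $I$, choose a closed immersion $e_I\colon P_I\to\A^{N_I}$ over $S$. Put
$$E_I=\prod_{I'\subset I}\A^{N_{I'}}.$$
The projections make $E$ a cube. The composites of $P_I\to P_{I'}$ with $e_{I'}$ define a morphism of cubes $P\to E$. The resulting maps $P_I\to Q_I\times E_I$ are closed immersions, since $e_I$ is one of their components. By \ref{bracket} (1), replacing $Q$ by $Q\times E$ does not change $\tau_{j-1}(Z)$.

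Now put $D_I=D(Q_I,P_I)$, with deformation parameter $t_j$. By \ref{defspace}, these form a cube of smooth affine schemes over $B\times\A^1=\A^j$. Write $G=\Gm^{r-j}$. Multiply the square of Lemma \ref{push} by $G$. By \ref{facts} (2), the result is cocartesian in $\cH(\A^r)$. So we obtain cocartesian squares
$$\begin{CD}
\langle P_I\times\Gm\times G\rangle @>>> \langle Q_I\times\Gm\times G\rangle\\
@VVV @VVV\\
\langle P_I\times\A^1\times G\rangle @>>> \langle D_I\times G\rangle,
\end{CD}$$
natural in $I$. The lower left corner is contractible by \ref{bracket} (3). Hence the cube $\langle D\times G\rangle$ is the cofiber of the upper row. Taking total cofibers gives $\tau_j(D)\simeq\tau_{j-1}(Z)$.
\end{proof}

\subsection{From pairs to hypersurfaces}

\begin{sbprop}\label{hyper}
Let $X\subset\A^N$ be a closed subscheme which is smooth over $S$ and whose conormal bundle is free of rank $c$. Let $f_1,\dots,f_m$ generate its ideal. Let $g$ be a polynomial on $\A^N$ which induces a smooth morphism $X\to\A^1$, and put $Y=X\cap\{g=0\}$. Then
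$$V=\Big\{(x,v)\in\A^N\times\A^m\ \Big|\ g(x)=\sum_{i=1}^m v_if_i(x)\Big\}$$
is smooth over $S$ of relative dimension $N+m-1$. If $V$ is pointed by an $S$-point, then
$$S^1\wedge V\simeq T^{\wedge c}\wedge(X/Y).$$
\end{sbprop}

\begin{proof}
Put $F=g-\sum v_if_i$, and let $(x,v)$ be a geometric point of $V$. If $x\notin X$, some derivative $\partial F/\partial v_i=-f_i$ is nonzero at this point. If $x\in X$, the restriction of $dF$ to the relative tangent space of $X$ at $x$ is $dg$, which is nonzero. This proves the first assertion.

Let $q\colon V\to\A^N$ be the projection. Over $\A^N\smallsetminus X$, the map $(f_i)\colon\cO^m\to\cO$ is surjective, and $q$ is a torsor under its kernel. The scheme $Z=q^{-1}(X)$ is $Y\times\A^m$. It is smooth over $S$ of relative dimension $N-c-1+m$, so it has codimension $c$ in $V$. The pullback of the conormal bundle of $X$ surjects onto the conormal bundle of $Z$. Both have rank $c$, so this surjection is an isomorphism.

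Trivialize the conormal bundle of $X$. By \ref{facts} (4), we get a morphism of cofiber sequences
$$\begin{CD}
(V\smallsetminus Z)_+ @>>> V_+ @>>> T^{\wedge c}\wedge(Y\times\A^m)_+\\
@VVV @VVV @VVV\\
(\A^N\smallsetminus X)_+ @>>> \A^N_+ @>>> T^{\wedge c}\wedge X_+,
\end{CD}$$
in which the right vertical arrow is induced by $Y\times\A^m\to Y\subset X$. The left vertical arrow is an equivalence by \ref{facts} (1). Hence the two other vertical arrows have equivalent cofibers. The cofiber of the middle one is $S^1\wedge V$, since $\A^N$ is contractible. The cofiber of the right one is $T^{\wedge c}\wedge(X/Y)$.
\end{proof}

The following lemma is standard.

\begin{sblem}\label{embed}
Let $U$ be a smooth affine $S$-scheme and $h\in\cO(U)$. There is a vector bundle $X\to U$ such that, for every sufficiently large $c$, $X$ has a closed immersion into an affine space with the following properties.

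{\rm (i)} The conormal bundle is free of rank $c$.

{\rm (ii)} The ideal of $X$ is generated by finitely many polynomials of degree $\le2$, one of which is a coordinate.

{\rm (iii)} The pullback of $h$ to $X$ is the restriction of a coordinate.
\end{sblem}

\begin{proof}
Choose a finitely generated projective module $P$ such that $\Omega_{U/S}\oplus P$ is free, of rank $d$ say. Put $X=\Spec\mathrm{Sym}(P)$. Since $X$ is affine, $\Omega_{X/S}$ is free of rank $d$.

Take a finite presentation of the $\cO(S)$-algebra $\cO(X)$ in which $h$ is a generator. Let $e$ bound the degrees of the relations. Add a variable for each monomial of degree between $2$ and $e$. For each new variable, add a quadratic relation which writes it as an original generator times the variable of a monomial of lower degree. The original relations now have degree $\le1$. This gives $X\subset\A^{N_0}$ defined by equations of degree $\le2$.

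The conormal module $C$ satisfies $C\oplus\cO_X^d\cong\cO_X^{N_0}$. For $s\ge\max(d,1)$, embed $X$ in $\A^{N_0+s}$ with the last $s$ coordinates zero. The new conormal module is $C\oplus\cO_X^s$, which is free of rank $N_0+s-d$.
\end{proof}

\subsection{Main theorem}

\begin{sbthm}\label{main}
Let $\cX$ be a finite pointed motivic space over $S$. Let $n\ge0$ be such that $\cX$ is represented by a finite cell complex of dimension $\le n$ {\rm(}Lemma {\rm\ref{cell})}, and let $b\ge n+1$. Then, for every sufficiently large $a$, there is a hypersurface $W$ of degree $\le3$ in an affine space, smooth over $S$ and pointed by an $S$-point, such that
$$W\simeq T^{\wedge a}\wedge\Gm^{\wedge b}\wedge\cX.$$
\end{sbthm}

\begin{proof}
Put $r=b$. The cell complex has dimension $\le r-1$. By Lemma \ref{cube} and Proposition \ref{pair}, there is an affine scheme $U$, smooth over $\A^r$, with
$$U/U_L\simeq\langle\Gm^r\rangle\wedge S^1\wedge\cX.$$
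The function $h=t_1+\dots+t_r-1$ is a smooth morphism $U\to\A^1$ whose zero scheme is $U_L$.

Apply Lemma \ref{embed} to $(U,h)$ with $c=a-1$; we may assume $c\ge r$. Let $X\subset\A^N$ be the resulting embedding. Let $f_1,\dots,f_m$ be as in (ii), with $f_1$ a coordinate, and let $g$ be the coordinate in (iii). Then $g$ is smooth on $X$. Its zero scheme $Y$ is a vector bundle over $U_L$, so $X/Y\simeq U/U_L$.

Let $V$ be the hypersurface of Proposition \ref{hyper}. It has degree $\le3$. It has an $S$-point: take any $x\in\A^N(S)$ with $f_1(x)=1$, and put $v=(g(x),0,\dots,0)$. By Proposition \ref{hyper} and Lemma \ref{torus},
$$S^1\wedge V\simeq T^{\wedge c}\wedge\langle\Gm^r\rangle\wedge S^1\wedge\cX\simeq T^{\wedge c}\wedge\Gm^{\wedge r}\wedge S^1\wedge\cX.$$
Finally, let $W=\{uw=g-\sum v_if_i\}$. By Corollary \ref{susp}, it is smooth and pointed, and
$$W\simeq\Gm\wedge S^1\wedge V\simeq T^{\wedge(c+1)}\wedge\Gm^{\wedge r}\wedge\cX.$$
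This is the required equivalence.
\end{proof}

\section{Mixed motives}\label{motives}

\subsection{Spectra and geometric motives}

\begin{sbpara}
Let $\SH(S)$ be the stable motivic homotopy category. Call a spectrum {\it finite} if it lies in the triangulated subcategory generated by the objects $T^{\wedge e}\wedge\Sigma^\infty X_+$, with $X$ smooth over $S$ and $e\in\Z$. These objects are compact generators. So every spectrum is a filtered colimit of finite spectra, and the compact spectra are the direct summands of the finite ones.
\end{sbpara}

\begin{sbprop}\label{stable}
For every finite spectrum $E$, there are integers $a,b\ge0$ and a pointed smooth affine hypersurface $W$ of degree $\le3$ such that
$$\Sigma^\infty W\simeq T^{\wedge a}\wedge\Gm^{\wedge b}\wedge E.$$
\end{sbprop}

\begin{proof}
Consider the spectra of the form $T^{\wedge(-e)}\wedge\Sigma^\infty\cX$ with $\cX$ a finite pointed space and $e\ge0$. They include the generators. They are stable under both shifts, since the inverse of $S^1$ is $T^{\wedge(-1)}\wedge\Gm$. For finite pointed spaces $\cX$ and $\cX'$, every morphism $\Sigma^\infty\cX\to\Sigma^\infty\cX'$ comes from a morphism $T^{\wedge e}\wedge\cX\to T^{\wedge e}\wedge\cX'$ of pointed spaces for some $e$ (\cite{V1}, Theorem 5.2). So they are also stable under cones. Hence $E$ has this form, and Theorem \ref{main} applies.
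\end{proof}

\begin{sbpara}
Let $k$ be a perfect field. Let $\DM_{\gm}(k)_\Q$ be the category of geometric motives with rational coefficients (\cite{V2}). It consists of the compact objects of the large category $\DM(k,\Q)$. There is a colimit preserving tensor functor $\gamma^*\colon\SH(k)\to\DM(k,\Q)$ which sends $\Sigma^\infty X_+$ to the motive $M(X)$. It sends $T$ to $\Q(1)[2]$ and $\Gm$ to $\Q(1)[1]$. Because the coefficients are rational, its right adjoint $\gamma_*$ is fully faithful (\cite{CD}, Theorems 14.2.9 and 16.1.4).
\end{sbpara}

\begin{sbthm}\label{summand}
Every object $M$ of $\DM_{\gm}(k)_\Q$ is a direct summand of $M(W)(-m)[-n]$ for some smooth affine hypersurface $W$ over $k$ of degree $\le3$ and some $m,n\ge0$.
\end{sbthm}

\begin{proof}
Write $\gamma_*M$ as a filtered colimit of finite spectra $E_\alpha$. Then $M\simeq\gamma^*\gamma_*M$ is the colimit of the $\gamma^*E_\alpha$. As $M$ is compact, it is a direct summand of some $\gamma^*E_\alpha$. Apply Proposition \ref{stable} to $E_\alpha$. Then $(\gamma^*E_\alpha)(a+b)[2a+b]$ is the reduced motive of the pointed variety $W$, which is a direct summand of $M(W)$.
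\end{proof}

\subsection{Jannsen's category}

\begin{sbpara}\label{real}
Let $k$ be a field which can be embedded in $\C$. Let $\MR(k)$ be the Tannakian category of mixed realizations over $k$ (\cite{Ja}, \S2; \cite{Hu1}). An object consists of de Rham, $\ell$-adic and Betti components with their filtrations and comparison isomorphisms.

Huber's realization functor (\cite{Hu2}) gives contravariant additive functors $H^i\colon\DM_{\gm}(k)_\Q\to\MR(k)$ with the following properties.

(1) For a smooth variety $U$, $H^i(M(U))$ is the usual realization $H^i(U)$.

(2) $H^i(M(-m)[-n])\cong H^{i+n}(M)(m)$.

(3) The K\"unneth formula holds, and $H^i(M^\vee)\cong H^{-i}(M)^\vee$.

Let $\MM_{\sm}(k)$ be the smallest full subcategory of $\MR(k)$ which contains the $H^i(U)$ for $U$ smooth and quasi-projective, and which is stable under finite direct sums, tensor products, duals and subquotients. Define $\MM_{\gm}(k)$ in the same way, starting from all the $H^i(M)$.
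\end{sbpara}

\begin{sbthm}\label{jannsen}
$(1)$ For every $M\in\DM_{\gm}(k)_\Q$ and every $i$, $H^i(M)$ is a direct summand of $H^n(W)(m)$ for some smooth affine hypersurface $W$ over $k$ of degree $\le3$ and some $m,n\ge0$.

$(2)$ We have $\MM_{\sm}(k)=\MM_{\gm}(k)$. Every object of this category is a subquotient of a single $H^n(W)(m)$ with $W$ as in $(1)$.
\end{sbthm}

\begin{proof}
We have $H^i(M)=H^0(M[-i])$. Apply Theorem \ref{summand} to $M[-i]$ and take $H^0$. By \ref{real} (1) and (2), this proves (1).

By \ref{real} (2) and (3), the subquotients of the objects $H^0(M)$ include all $H^i(M)$ and are stable under direct sums, tensor products and duals. So they are exactly the objects of $\MM_{\gm}(k)$. By (1), each of them is a subquotient of some $H^n(W)(m)$. This last object lies in $\MM_{\sm}(k)$, because $\Q(1)$ is the dual of $H^1(\Gm)$. Thus $\MM_{\gm}(k)\subset\MM_{\sm}(k)$. The opposite inclusion follows from \ref{real} (1).
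\end{proof}

\begin{sbpara}
In characteristic $0$, the motive of any variety is geometric (\cite{V2}, \S4.1). So Jannsen's category contains $H^i(X,Y)$ for every variety $X$ and every closed subvariety $Y$. For the same reason it contains the realizations of the mixed Tate motives over a number field, and those of the truncated algebras of paths constructed in \cite{DG}, \S3.
\end{sbpara}

\subsection{Nori motives and periods}

In this subsection $k$ is a subfield of $\C$.

\begin{sbcor}\label{nori}
Every Nori motive over $k$ with rational coefficients is a subquotient of $H^n(W)(m)$ for some smooth affine hypersurface $W$ of degree $\le3$ and some $m,n$.
\end{sbcor}

\begin{proof}
The functors $H^i$ lift to Nori's category, with the properties \ref{real} (1) and (2), and they send the motive of a pair $(X,Y)$ to the Nori motive $H^i(X,Y)$ (\cite{Har}; \cite{HMS}, Chapter 10). Every Nori motive is a subquotient of a finite direct sum of objects $H^i(X,Y)(j)$ (\cite{HMS}, Chapters 7 and 9). Such a sum is $H^0(M)$ for one geometric motive $M$. Now apply Theorem \ref{summand}.
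\end{proof}

\begin{sbcor}\label{periods}
Let $P\in\C$ be a period of a pair $(X,Y)$ over $k$, that is, the pairing of a class in $H^i_{\mathrm{dR}}(X,Y)$ with a class in $H_i(X(\C),Y(\C);\Q)$. Then there are a smooth affine hypersurface $W$ over $k$ of degree $\le3$, a closed algebraic differential form $\omega$ on $W$, an integral cycle $\delta$ on $W(\C)$, and $m\ge0$ such that
$$(2\pi i)^mP=\int_\delta\omega.$$
\end{sbcor}

\begin{proof}
By Theorem \ref{jannsen} (1), $H^i(X,Y)(-m)$ is a direct summand of some $H^n(W)$. Hence $(2\pi i)^mP$ is the pairing of a class in $H^n_{\mathrm{dR}}(W)$ with a class in $H_n(W(\C),\Q)$. Rescaling the two classes by inverse rational factors, we may assume that the second is integral. The first is represented by a closed algebraic form, since $W$ is smooth and affine.
\end{proof}

For $k=\Q$, this applies to all the periods of Kontsevich and Zagier (\cite{KoZ}; \cite{HMS}, Chapter 12).

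\section{Examples}\label{examples}

\subsection{The need for twists}

Here $k=\C$. Recall that for a smooth variety $U$, the weights of $H^n(U)$ lie between $n$ and $2n$ (\cite{De1}).

\begin{sbpara}\label{kummer}
Let $\alpha\in\C^\times$ be not a root of unity. The Kummer motive $K=H^1(\Gm,\{1,\alpha\})$ is a nonsplit extension of $\Q(-1)$ by $\Q$. A direct sum of cohomology groups of smooth varieties splits into a part of weight $0$ and a part of positive weights, and so does each of its subquotients. Hence $K$ is not such a subquotient, and the Tate twist in Theorem \ref{jannsen} is necessary.

One twist is enough for $K$. Consider the smooth affine surface
$$D=D(\Gm,\{1,\alpha\})=\{uw=(x-1)(x-\alpha),\ x\ne0\}.$$
The curve $\{u=1\}\cong\Gm$ is a retract of $D$. By Lemma \ref{push}, the quotient of $D$ by this curve is $\Gm\wedge(\Gm/\{1,\alpha\})$. Therefore $H^2(D)(1)\cong K$.
\end{sbpara}

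\begin{sbpara}
The simplicial sphere $S^n$ is a finite cell complex of dimension $\le n$. The reduced cohomology of $T^{\wedge a}\wedge\Gm^{\wedge b}\wedge S^n$ is $\Q(-a-b)$, placed in degree $2a+b+n$. If this space is equivalent to a smooth variety, then $2a+2b\ge2a+b+n$, that is, $b\ge n$. So the bound $b\ge n+1$ in Theorem \ref{main} can be lowered by at most one.
\end{sbpara}

\subsection{Motivic spheres}

\begin{sbpara}
For $j=i$ and $j=i+1$, the sphere $S^i\wedge\Gm^{\wedge j}$ is represented over $\Z$ by a smooth affine quadric, and for $j<i$ it has no smooth affine model (\cite{ADF}). The authors of \cite{ADF} expected that there is no such model for $j>i+1$ either. Theorem \ref{main} with $\cX=S^0$ shows that this expectation fails. In this case one can start directly from the pair $(\Gm^r,\Gm^r\cap L)$, and the equations are short.
\end{sbpara}

\begin{sbprop}
Let $S=\Spec\Z$ and $r\ge1$. The hypersurface
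$$uw=t_1+\dots+t_r-1-\sum_{l=1}^rv_l(s_lt_l-1)$$
in $\A^{3r+2}$ is smooth and is equivalent to $S^r\wedge\Gm^{\wedge(2r+1)}$. Consequently, $S^i\wedge\Gm^{\wedge j}$ has a smooth affine model over $\Z$ whenever $i\le j\le2i+1$.
\end{sbprop}

\begin{proof}
Embed $X=\Gm^r$ in $\A^{2r}$ by the equations $f_l=s_lt_l-1$. The conormal bundle is free of rank $r$. Put $g=t_1+\dots+t_r-1$, and let $V$ be as in Proposition \ref{hyper}. It contains the point where $t_1=1$ and all other coordinates are $0$. By Proposition \ref{hyper} and Lemma \ref{torus},
$$S^1\wedge V\simeq T^{\wedge r}\wedge\langle\Gm^r\rangle\simeq S^r\wedge\Gm^{\wedge2r}.$$
Corollary \ref{susp} gives the first assertion. If $i+2\le j\le2i+1$, take $r=j-i-1$, so that $r\le i$, and apply Corollary \ref{susp} a further $i-r$ times. The cases $j=i$ and $j=i+1$ are the quadrics.
\end{proof}

\end{document}
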